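\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\f}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\St}{\mathrm{St}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Syl}{Syl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
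\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{no}[theo]{Notation}
\newtheorem{hypth}[theo]{Hypotheses}
\newtheorem{ques}[theo]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Derived equivalent blocks with nonisomorphic fusion systems]{Rigid automorphisms and derived equivalent blocks with nonisomorphic fusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A block of a finite group over a complete discrete valuation ring of characteristic zero has an associated saturated fusion system. Splendid and basic derived equivalences preserve this fusion system, and it has been an open problem whether all derived equivalences do. We show that they do not. For each $n$, we construct two finite groups with isomorphic Sylow $2$-subgroups and nonisomorphic $2$-fusion systems whose principal blocks are derived equivalent over the $2$-adic integers and isomorphic modulo $2^n$. The groups are extensions of $\PSL_2(q^4)$ that differ by the noninner rigid automorphism of its linking system. This automorphism is inner on the principal block, and the cocycle that it leaves behind is cancelled by two spherical twists.
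\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, and let $\cO$ be a complete discrete valuation ring of characteristic zero whose residue field $k$ is algebraically closed of characteristic $p$. A block of the group algebra $\cO G$ of a finite group $G$ has a defect group $S$ and a saturated fusion system over $S$ \cite[Part IV]{AKO11}. For the principal block $B_0(\cO G)$, these are a Sylow $p$-subgroup $S$ of $G$ and the fusion system $\f_S(G)$. Conjectures such as Brou\'e's predict the derived category of a block from $p$-local information. The basic problem in the other direction is to decide how much $p$-local information the derived category retains.

\begin{ques}\label{ques: main}
If two blocks of finite groups are derived equivalent over $\cO$, must their fusion systems be isomorphic?
\end{ques}

The same question is asked for Morita equivalences and for stable equivalences of Morita type, and with defect groups in place of fusion systems. This circle of problems is the subject of Puig's monograph \cite{Pui99}; see also \cite{Lin18} and \cite[Remark 1.7]{BKL20}. Puig proved that fusion systems are preserved by basic Rickard equivalences, a class which includes the splendid ones, and by stable equivalences of Morita type with endopermutation source. Boltje and Perepelitsky proved the same for $p$-permutation equivalences \cite{BP20}. Each of these theorems has a hypothesis on the vertices or sources of the bimodules involved. With no such hypothesis, Roggenkamp and Scott showed that a finite $p$-group is determined by its $p$-adic group ring \cite{RS87}, and Puig showed that nilpotency of a block is preserved by stable equivalences of Morita type over $\cO$ \cite[Section 8]{Pui99}. Zhang and Zhou have recently proved that nilpotency is also preserved by Morita equivalences over $k$ \cite{ZZ26}.

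Over the residue field, local structure is not preserved in general. Garc\'ia-Lucas, Margolis, and del R\'io found nonisomorphic $2$-groups with isomorphic group algebras over $\F_2$ \cite{GMR22}. Their examples do not bear on Question \ref{ques: main}. Indeed, Margolis and Sakurai showed that the group algebras in question are already nonisomorphic over $\Z/4\Z$ \cite{MS25}.

In this paper, we give a negative answer to Question \ref{ques: main}. The idea comes from Villareal's classification of the noninner rigid automorphisms of the linking systems of the groups of Lie type \cite{Vil25}. His first family of examples arises from a field automorphism of order $2$ which moves a Sylow $2$-subgroup of $\SL_2$ only by central elements, and which therefore centralizes a Sylow $2$-subgroup of $\PSL_2$ (see \cite[Theorem 1.1 and Section 5.3]{Vil25}, and also \cite{BLO03}). Twisting a group extension by this automorphism preserves the Sylow subgroup, but it can change the fusion system. We show that the derived category need not detect the change.

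\begin{theo}[Main Result]\label{theo: main}
Let $q\equiv1\pmod 4$ be a prime power and let $n\geq0$. Let $\vp$ be the automorphism of $N=\PSL_2(q^4)$ that raises matrix entries to the $q$th power, and set
\[
Y=\langle t,y\mid t^{16}=y^{2^{n+2}}=1,\ yty^{-1}=t^5\rangle .
\]
Let $G_+$ and $G_-$ be the semidirect products $N\rtimes Y$ in which $t$ acts trivially and $y$ acts as $\vp$ and as $\vp^{-1}$, respectively. Then the following hold:
\begin{enumerate}
\item $B_0(\Z_2G_+)$ and $B_0(\Z_2G_-)$ are derived equivalent as $\Z_2$-algebras;
\item the reductions of $B_0(\Z_2G_+)$ and $B_0(\Z_2G_-)$ modulo $2^n$ are isomorphic rings; and
\item $G_+$ and $G_-$ have isomorphic Sylow $2$-subgroups, but their $2$-fusion systems are not isomorphic.
\end{enumerate}
\end{theo}

When $q=5$ and $n=0$, the common defect group has order $2^{10}$. Part (2) shows in addition that there is no $n$ for which the fusion system of a principal $2$-block is always determined by the isomorphism type of the block modulo $2^n$. Direct products give the following consequence.

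\begin{cor}\label{cor: many}
Let $p=2$ and $r\geq1$. There are $r+1$ finite groups with isomorphic Sylow $2$-subgroups and pairwise nonisomorphic $2$-fusion systems whose principal blocks over $\cO$ are all derived equivalent, and hence stably equivalent of Morita type. There is no basic Rickard equivalence and no $p$-permutation equivalence between any two of these blocks.
\end{cor}

To prove Theorem \ref{theo: main}, we work with the block $b=B_0(\Z_2N)$. The automorphisms $\vp$ and $\vp^{-1}$ differ by $\vp^2$, which is the automorphism taken from \cite{Vil25}. In Section \ref{sec: units}, we find explicit units of $b$ that induce $\vp^2$. For such a unit $v$, the fourth power $v^4$ is central, and it measures the difference between the two blocks as crossed products over $b$. In Section \ref{sec: derived}, we construct a derived self-equivalence of $b$ as a product of two spherical twists. It commutes with $\vp$, but it respects the relation $\vp^4=1$ only up to a central unit $c$. We show that $v$ can be chosen with $v^4=c$, so that the two discrepancies cancel. In Section \ref{sec: fusion}, we distinguish the two fusion systems.

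Several of our tools are due to others. The use of a class sum to realize an automorphism centralizing a Sylow subgroup as an inner automorphism of a block is in the tradition of Alperin, Dade, and Koshitani and K\"ulshammer \cite{Alp76,Dad77,KK96}. Spherical twists are due to Seidel and Thomas \cite{ST01} and to Rouquier and Zimmermann \cite{RZ03}. Induction of an invariant tilting complex to a crossed product is studied by Marcus in \cite{Mar03}. We prove the versions that we need.

Our blocks have isomorphic defect groups, and the equivalence that we construct is not a Morita equivalence. Thus we do not settle whether defect groups are derived invariants over $\cO$, nor whether fusion systems are Morita invariants over $\cO$. The method is also special to the prime $2$, since rigid automorphisms of centric linking systems are inner at odd primes \cite{Oli13,GL16}.

\subsection*{Notation and terminology}
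Throughout, $R=\Z_2$ is the ring of $2$-adic integers and $K$ is an algebraic closure of $\Q_2$. For $j\geq2$, we set $U_j=1+2^jR$. Squaring is an isomorphism $U_j\to U_{j+1}$, and $U_j/U_{j+2}$ is cyclic of order $4$. The largest power of $2$ dividing an integer $l$ is denoted by $l_2$. Modules are finitely generated left modules unless we say otherwise, and complexes are indexed cohomologically. We write $\cK(\Lambda)$ for the homotopy category of bounded complexes of projective $\Lambda$-modules, and $\langle E\rangle$ for the smallest full triangulated subcategory that contains $E$ and is closed under isomorphisms and direct summands. An unadorned tensor product is taken over $R$.

\section{Background on blocks and derived equivalences}

Our general references are \cite{AKO11} for fusion systems and \cite{Lin18} for blocks.

\subsection{Principal blocks and fusion systems}
The principal $2$-block idempotent of a finite group $G$ lies in $RG$, so that $B_0(\cO G)=\cO\otimes B_0(RG)$ when $p=2$. If $N$ is a normal subgroup of $2$-power index in $G$, then only one block of $G$ covers the principal block of $N$. Hence $G$ and $N$ have the same principal block idempotent.

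An isomorphism between fusion systems over $S$ and $S'$ is a group isomorphism $S\to S'$ that carries the morphisms of the first system onto those of the second. We use the following results. Only the first is needed for Theorem \ref{theo: main}.

\begin{theo}\label{theo: fusion facts}
\leavevmode
\begin{enumerate}
\item[(a)] \textup{(Puig; see \cite[Section I.7]{AKO11})} If $S\in\Syl_p(G)$, then $S\cap O^p(G)$ is the hyperfocal subgroup of $\f_S(G)$. In particular, it is determined by $\f_S(G)$.
\item[(b)] \textup{(\cite{Oli22})} A saturated fusion system over a finite $p$-group is a direct product of indecomposable fusion systems, and the factors are unique up to order and isomorphism.
\item[(c)] \textup{(\cite[Section 19]{Pui99}, \cite{BP20})} Blocks that are related by a basic Rickard equivalence or by a $p$-permutation equivalence have isomorphic fusion systems.
\end{enumerate}
\end{theo}

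\subsection{Tilting complexes}
Let $\Lambda$ be an $R$-algebra that is free of finite rank over $R$. An object $T$ of $\cK(\Lambda)$ is a \emph{tilting complex} if $\Hom_{\cK(\Lambda)}(T,T[i])=0$ for all $i\neq0$ and $\langle T\rangle=\cK(\Lambda)$.

\begin{theo}[\cite{Ric89,Ric91}]\label{theo: rickard}
Let $\Lambda$ and $\Gamma$ be $R$-algebras that are free of finite rank. They are derived equivalent as $R$-algebras if and only if $\Gamma\cong\End_{\cK(\Lambda)}(T)^{\op}$ as $R$-algebras for some tilting complex $T$. In that case, $\Lambda\otimes A$ and $\Gamma\otimes A$ are derived equivalent for each $R$-algebra $A$ that is free of finite rank, and $\cO\otimes\Lambda$ and $\cO\otimes\Gamma$ are derived equivalent as $\cO$-algebras when $p=2$.
\end{theo}

We also recall that a derived equivalence between blocks over $\cO$ induces a stable equivalence of Morita type; see \cite{Ric91} and \cite{Lin18}.

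\subsection{Spherical complexes}
Suppose now that $\Lambda$ is symmetric, as is any block of a group algebra over $R$. For projective modules $P$ and $P'$, the $R$-dual of $\Hom_\Lambda(P,P')$ is then naturally isomorphic to $\Hom_\Lambda(P',P)$.

\begin{defn}
An object $E$ of $\cK(\Lambda)$ is \emph{spherical} if $\Hom_{\cK(\Lambda)}(E,E[i])=0$ for all $i\neq0$ and $\End_{\cK(\Lambda)}(E)$ is free of rank $2$ over $R$. For such an $E$, we set
\[
X_E=\Cone\bigl(\Hom^\bullet_\Lambda(E,\Lambda)\otimes E\longrightarrow\Lambda\bigr),
\]
where the map is evaluation. This is a complex of $\Lambda$-$\Lambda$-bimodules. On the tensor product, $\Lambda$ acts from the left through $E$ and from the right through $\Hom^\bullet_\Lambda(E,\Lambda)$.
\end{defn}

The next lemma is the theorem on spherical twists of \cite{ST01,RZ03}. We include a proof because we need it over $R$.

\begin{lem}\label{lem: twist}
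If $E$ is spherical, then $F=X_E\otimes_\Lambda-$ is a self-equivalence of $\cK(\Lambda)$.
\end{lem}

\begin{proof}
Write $\cK=\cK(\Lambda)$ and $\mathcal H(M)=\Hom^\bullet_\Lambda(E,M)$. For $M\in\cK$, there are natural identifications
\[
F(M)=\Cone(\mathcal H(M)\otimes E\to M),\qquad
\mathcal H(F(M))=\Cone(\mathcal H(M)\otimes \mathcal H(E)\to \mathcal H(M)),
\]
where the maps are evaluation and composition. Choose a chain map $\kappa\colon E\to E$ such that the classes of $1$ and $\kappa$ form a basis of $\End_\cK(E)$. The inclusion $R1\oplus R\kappa\to \mathcal H(E)$ is a quasi-isomorphism between bounded complexes of free $R$-modules, so it is a homotopy equivalence.

The evaluation map $(R1\oplus R\kappa)\otimes E\to E$ is split surjective. Identifying its kernel with $E$, we obtain a homotopy equivalence
\[
j\colon E[1]\to F(E),\qquad \omega\mapsto\kappa\otimes\omega-1\otimes\kappa(\omega).
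\]
In the same way, the composition map $\mathcal H(M)\otimes(R1\oplus R\kappa)\to \mathcal H(M)$ is split surjective, and
\[
\mathcal H(M)[1]\to \mathcal H(F(M)),\qquad f\mapsto f\kappa\otimes1-f\otimes\kappa
\]
is a homotopy equivalence. It sends a chain map $f\colon E\to M$ to $F(f)\circ j$. Therefore,
\begin{equation}\label{eq: ff on E}
F\colon\Hom_\cK(E,M)\to\Hom_\cK(F(E),F(M))\quad\text{is bijective for all }M\in\cK.
\end{equation}

Set $F'=\Hom^\bullet_\Lambda(X_E,-)$. Since $\Lambda$ is symmetric, the $R$-dual of $\mathcal H(\Lambda)$ is isomorphic to $E$. Thus the inclusion $\Lambda\to X_E$ gives a triangle
\[
F'(M)\to M\to \mathcal H(M)\otimes E\to F'(M)[1],
\]
whose third term lies in $\langle E\rangle$. In particular, $F'$ takes $\cK$ to $\cK$ and is right adjoint to $F$.

Let $C$ be the cone of the unit $M\to F'F(M)$. The composite $M\to F'F(M)\to F(M)$ is the canonical inclusion. Both this composite and the map $F'F(M)\to F(M)$ have cones in $\langle E\rangle$, so $C\in\langle E\rangle$ by the octahedral axiom. On the other hand, \eqref{eq: ff on E} and adjunction give $\Hom_\cK(E[i],C)=0$ for all $i$. Hence $\Hom_\cK(C,C)=0$, so $C=0$ and $F$ is fully faithful.

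Since idempotents split in $\cK$, the essential image of $F$ is a triangulated subcategory closed under direct summands. It contains $E$ and $F(\Lambda)$. It therefore contains $\Lambda$, and so it is all of $\cK$.
\end{proof}

\section{Background on the groups $\PSL_2$}

\subsection{The principal $2$-block}\label{sub: block}
Let $s$ be an odd prime power, $\F=\F_{s^2}$, $N=\PSL_2(\F)$, and $b=B_0(RN)$. For a character $\theta\colon\F^\times\to K^\times$ with $\theta(-1)=1$, let $W_\theta$ be the space of functions $f\colon\F^2\setminus\{0\}\to K$ such that $f(\lambda x)=\theta(\lambda)f(x)$ for all $\lambda\in\F^\times$. The group $N$ acts on $W_\theta$ by $(gf)(x)=f(g^{-1}x)$. These are the principal series representations.

Parts (a) and (b) of the following theorem can be found in \cite{Bon11,Bur76}. Part (c) is due to Erdmann \cite{Erd77}; the block is of type $D(3\mathcal A)_1$ in the tables of \cite{Erd90}.

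\begin{theo}\label{theo: block}
\leavevmode
\begin{enumerate}
\item[(a)] The irreducible characters in $b$ are the constituents of the $W_\theta$ with $\theta$ of $2$-power order. If $\theta=1$, then $W_\theta$ affords $1+\St$, where $\St(1)=s^2$. If $\theta$ has order $2$, then $W_\theta$ affords $\xi_1+\xi_2$. The characters $\xi_1$ and $\xi_2$ have degree $(s^2+1)/2$ and take different values on each nonidentity unipotent element. If $\theta$ has order at least $4$, then $W_\theta$ affords an irreducible character $\chi_\theta$. The characters $1,\St,\xi_1,\xi_2$ are integer valued.
\item[(b)] The algebra $\overline{\F}_2\otimes b$ has three simple modules $L_0,L_1,L_2$, where $L_0$ is trivial, and its decomposition matrix is given in Table \ref{tab: dec}.
\item[(c)] The radical of the projective cover of $L_0$ has head $L_1\oplus L_2$. The projective covers of $L_1$ and $L_2$ are uniserial.
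\end{enumerate}
\end{theo}

By (a) and (b), the Brauer characters of the $L_i$ are integer valued. So $\F_2$ is a splitting field for $b/2b$, and (c) also holds over $\F_2$. From now on, we regard $L_i$ as an $\F_2N$-module and write $P_i$ for its projective cover as a $b$-module. If $\Phi_i$ is the character of $P_i$, then Table \ref{tab: dec} gives
\begin{equation}\label{eq: characters}
\Phi_0-\Phi_1-\Phi_2=1-\St,\qquad \Phi_1-\Phi_2=\xi_1-\xi_2 .
\end{equation}

\subsection{Notation and hypotheses}
The following notation and hypotheses are in force for the rest of the paper.

\begin{no}\label{not: main}
Let $q\equiv1\pmod4$ be a prime power, set $s=q^2$, and keep the notation of Section \ref{sub: block}.
\begin{enumerate}
\item[(A)] Let $\vp$ be the automorphism of $\PGL_2(\F)$ that raises entries to the $q$th power, and set $\alpha=\vp^2$. We use the same letters for the induced automorphisms of $N$ and $b$. Thus $\vp$ has order $4$ on $N$. For scalars, vectors, and matrices over $\F$, a bar denotes the entrywise $s$th power.
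\item[(B)] Set $2^a=(s^2-1)_2=|N|_2$. Then $a\geq4$, $(s-1)_2=2^{a-1}$, and $(q-1)_2=2^{a-2}$.
\item[(C)] Set $h=(s+1)/2$ and $m=(s^2+1)/2$.
\item[(D)] Fix $\zeta\in\F^\times$ of order $2^a$. Let $d$ and $w$ be the images in $\PGL_2(\F)$ of $\left(\begin{smallmatrix}\zeta&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Set $z=d^{2^{a-1}}$ and $D=\langle d^2,w\rangle$. Then $w$ inverts $d$, and $D$ is a dihedral Sylow $2$-subgroup of $N$ with center $\langle z\rangle$.
\end{enumerate}
\end{no}

\begin{hypth}\label{hyp: main}
Let $Y$ be a finite $2$-group and $\pi\colon Y\to\Z/4\Z$ a homomorphism. Let $G_\pm$ be the semidirect product $N\rtimes Y$ in which $g\in Y$ acts as $\vp^{\pm\pi(g)}$. Set $B_\pm=B_0(RG_\pm)$, so that $B_\pm=\bigoplus_{g\in Y}bg$ is a skew group algebra of $Y$ over $b$.
\end{hypth}

Since $\vp$ fixes a nonidentity unipotent element of $N$, it fixes each of $1,\St,\xi_1,\xi_2$. Hence it fixes the isomorphism class of each $L_i$ and each $P_i$. We also note that $(h-1)_2=2^{a-2}$ and $(m-1)_2=(s-1)_2=2^{a-1}$. So $h$ generates the cyclic group $U_{a-2}/U_a$ of order $4$, and
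\begin{equation}\label{eq: congruences}
m\equiv s\equiv h^2\pmod{2^a}.
\end{equation}

\section{The rigid automorphism acting on the principal block}\label{sec: units}

In this section, we show that $\alpha$ is an inner automorphism of $b$, and we determine enough of the possible fourth powers of the units that induce it. We begin with the calculation from \cite[Section 5.3]{Vil25}, written for $\PGL_2$ in place of $\SL_2$.

\begin{lem}\label{lem: rigid}
We have $\alpha(d)=dz$ and $\alpha(w)=w$. In particular, $\alpha$ centralizes $D$, and the same group $S=D\rtimes Y$ is a Sylow $2$-subgroup of both $G_+$ and $G_-$.
\end{lem}

\begin{proof}
We have $\vp(w)=w$ and $\vp(d)=d^q$, while $q^2\equiv1+2^{a-1}\pmod{2^a}$. So $\alpha(d)=dz$ and $\alpha(d^2)=d^2$. It follows that $\vp$ and $\vp^{-1}$ normalize $D$ and agree on it.
\end{proof}

\subsection{Some central units}
For $x_1,\dots,x_4\in\Q_2$, let $[x_1,x_2,x_3,x_4]$ be the central element of $\Q_2\otimes b$ that acts as $x_1,x_2,x_3,x_4$ on the modules affording $1,\St,\xi_1,\xi_2$, respectively, and as the identity on those affording the $\chi_\theta$. These elements are fixed by $\vp$, and they multiply componentwise.

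\begin{lem}\label{lem: central}
Let $n\geq0$. If $x_1,\dots,x_4\in U_{a+n}$, then $[x_1,x_2,x_3,x_4]$ is a unit of $b$ that lies in $1+2^nb$.
\end{lem}

\begin{proof}
If $\chi$ is one of the four characters, then its central idempotent $e_\chi$ satisfies $2^ae_\chi\in b$, because $\chi$ is integer valued and $|N|_2=2^a$. The element in question is
\[
1+(x_1-1)e_1+(x_2-1)e_{\St}+(x_3-1)e_{\xi_1}+(x_4-1)e_{\xi_2},
\]
and its inverse has the same form.
\end{proof}

\subsection{Units that induce $\alpha$}

\begin{prop}\label{prop: units}
After a suitable labelling of $\xi_1$ and $\xi_2$, there are units $u_1$ and $u_{-1}$ of $b$ such that $\vp(u_\ep)=u_\ep$ and $u_\ep xu_\ep^{-1}=\alpha(x)$ for all $x\in b$ and $\ep=\pm1$, and such that
\[
u_1^2=\Bigl[\frac mh,\frac m{sh},\frac sh,\frac1h\Bigr]^2,\qquad
u_{-1}^2=\Bigl[\frac mh,\frac m{sh},\frac1h,\frac sh\Bigr]^2 .
\]
\end{prop}

\begin{proof}
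Fix $\ep=\pm1$ and set $\mathcal A=\{A\in\SL_2(\F)\mid A\bar A=\ep I\}$. This set is stable under $A\mapsto-A$, under raising entries to the $q$th power, and under $A\mapsto gA\bar g^{-1}$ for $g\in\SL_2(\F)$. Let $v_\ep\in RN$ be the sum of the elements in the image of $\mathcal A$. Then $\vp(v_\ep)=v_\ep$ and $v_\ep x=\alpha(x)v_\ep$ for all $x\in RN$. In particular, $v_\ep^2$ is central. We compute its action on the modules $W_\theta$.

The maps $x\mapsto A\bar x$, for $A\in\mathcal A$, form the set $\mathcal T$ of all bar-semilinear maps $\tau$ of $\F^2$ such that $\tau^2=\ep$ and $\det(\tau x,\tau x')=\overline{\det(x,x')}$ for all $x,x'$. We have $v_\ep^2=v_\ep\alpha(v_\ep)=\frac14\sum_{\tau,\tau'\in\mathcal T}\tau\tau'$ in $KN$, and $(\tau\tau')^{-1}=\tau'\tau$. So $v_\ep^2$ acts on even functions as $Z^2$, where
\[
(Zf)(x)=\frac12\sum_{\tau\in\mathcal T}f(\tau x).
\]

Given nonzero vectors $x$ and $x'$, we count the $\tau\in\mathcal T$ with $\tau x=x'$. Suppose first that $\delta=\det(x,x')$ is nonzero. Then $\tau x'=\ep x$, which determines $\tau$, and this map lies in $\mathcal T$ if and only if $\bar\delta=-\ep\delta$. Suppose next that $x'=\lambda x$. Then we must have $\lambda\bar\lambda=\ep$. Assume this, and choose $x_1$ with $\det(x,x_1)=1$. The determinant condition says that $\tau x_1=\mu x+\lambda^{-1}x_1$ for some $\mu\in\F$, and then
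\[
\tau^2x_1=\lambda(\bar\mu+\ep\mu)x+\ep x_1 .
\]
Hence there are exactly $s$ choices of $\tau$. It follows that for $f\in W_\theta$,
\begin{equation}\label{eq: Z}
Zf=\frac s2\Bigl(\sum_{\lambda\bar\lambda=\ep}\theta(\lambda)\Bigr)f+\frac12\Bigl(\sum_{\delta\neq0,\ \bar\delta=-\ep\delta}\theta(\delta)\Bigr)Jf,
\qquad (Jf)(x)=\sum_{\det(x,x')=1}f(x').
\end{equation}

Let $\theta$ have $2$-power order. The first sum in \eqref{eq: Z} runs over the coset of the subgroup of order $s+1$ that contains an element $\lambda_0\in\F_s$ with $\lambda_0^2=\ep$. Since $s+1\equiv2\pmod4$ and $\theta(-1)=1$, this sum is $(s+1)\theta(\lambda_0)=\pm(s+1)$. The second sum runs over $\delta_0\F_s^\times$, where $\delta_0=\zeta$ if $\ep=1$ and $\delta_0=1$ if $\ep=-1$. Moreover, $\theta$ is trivial on $\F_s^\times$ if and only if $\theta^2=1$. Thus, on $W_\theta$,
\[
Z=\begin{cases}
\pm sh&\text{if }\theta^2\neq1,\\[2pt]
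sh+\theta(\delta_0)\frac{s-1}2J&\text{if }\theta^2=1.
\end{cases}
\]

If $\theta=1$, then $J$ is the adjacency operator of the complete graph on the projective line. It acts as $s^2$ on the constant functions and as $-1$ on the Steinberg module. So $Z$ acts on these as $sm$ and $m$.

Suppose that $\theta$ has order $2$. Then $J$ is an $N$-endomorphism of $W_\theta$. Take a basis of $W_\theta$ that consists of functions supported on single lines. In this basis, each diagonal entry of $J$ is $0$, and each diagonal entry of $J^2$ is $s^2\theta(-1)=s^2$. Since $\xi_1$ and $\xi_2$ are distinct and of equal degree, $J$ acts on the two constituents by opposite scalars whose square is $s^2$. Label them so that $J$ acts as $-s$ on $\xi_1$ and as $s$ on $\xi_2$. As $\theta(\delta_0)=-\ep$, the operator $Z$ acts on $\xi_1,\xi_2$ as $s^2,s$ if $\ep=1$, and as $s,s^2$ if $\ep=-1$.

Let $u_\ep$ be the component in $b$ of $(sh)^{-1}v_\ep$; note that $sh$ is odd. Then $u_\ep^2$ is as stated. It is a unit, because $Z(b)$ is a local ring and $u_\ep^2$ acts on the trivial module by a unit of $R$.
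\end{proof}

\begin{prop}\label{prop: fourth root}
Let $\lambda,\mu\in U_a\setminus U_{a+1}$. There is a unit $v$ of $b$ such that $\vp(v)=v$, $vxv^{-1}=\alpha(x)$ for all $x\in b$, and
\[
v^4=[\lambda,\lambda^{-1},\mu,\mu^{-1}].
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop: units} and \eqref{eq: congruences}, we have $u_\ep^4=[x_1,x_2,x_3,x_4]^4$, where $x_1,\dots,x_4$ are congruent to $h,h^{-1},h^\ep,h^{-\ep}$ modulo $U_a$. Each of $h^4$, $\lambda$, and $\mu$ generates the cyclic group $U_a/U_{a+2}$ of order $4$. So there are signs $\eta$ and $\ep$ with $\lambda\in h^{4\eta}U_{a+2}$ and $\mu\in h^{4\eta\ep}U_{a+2}$. Since $U_{a+2}$ consists of the fourth powers of the elements of $U_a$, we obtain
\[
[\lambda,\lambda^{-1},\mu,\mu^{-1}]\,u_\ep^{-4\eta}=[y_1,y_2,y_3,y_4]^4
\]
for some $y_1,\dots,y_4\in U_a$. By Lemma \ref{lem: central}, we may take $v=[y_1,y_2,y_3,y_4]\,u_\ep^\eta$.
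\end{proof}

\section{Derived equivalence of $B_+$ and $B_-$}\label{sec: derived}

In this section, we prove that $B_+$ and $B_-$ are derived equivalent for every choice of $Y$ and $\pi$. We first find spherical complexes that realize the two virtual characters in \eqref{eq: characters}. We then show that the product of the corresponding twists gives rise to a central unit of the form that appears in Proposition \ref{prop: fourth root}.

An $R$-linear map $\sigma$ between $b$-modules is called \emph{$\vp$-semilinear} if $\sigma(x\omega)=\vp(x)\sigma(\omega)$ for all $x\in b$ and all $\omega$.

\subsection{Two spherical complexes}

\begin{lem}\label{lem: spherical}
Let $(\chi,\psi)$ be $(1,\St)$ or $(\xi_1,\xi_2)$. There is a spherical complex $E\in\cK(b)$, concentrated in degrees $-1$ and $0$, such that
\begin{enumerate}
\item[(a)] $H^0(\Q_2\otimes E)$ affords $\chi$ and $H^{-1}(\Q_2\otimes E)$ affords $\psi$; and
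\item[(b)] $E$ has a $\vp$-semilinear chain automorphism $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case, set $P=P_0$ and $P'=P_1\oplus P_2$. In the second, set $P=P_1$ and $P'=P_2$. Let $I$ be the sum of the images of all homomorphisms $P'/2P'\to P/2P$. We apply Theorem \ref{theo: block}(c). In the first case, $I$ is the radical of $P/2P$ and has head $L_1\oplus L_2$. In the second, $L_2$ is a composition factor of the uniserial module $P/2P$, and $I$ is the largest submodule with head $L_2$. In both cases, $P'/2P'$ is a projective cover of $I$.

Lift a covering map to $\partial\colon P'\to P$, and let $E$ be the complex $P'\xrightarrow{\partial}P$. By projectivity, every homomorphism $P'/2P'\to P/2P$ factors through the covering map. So, using Nakayama's lemma,
\begin{equation}\label{eq: approx}
\Hom_b(P',P)=\partial\circ\End_b(P')\qquad\text{and}\qquad\ker\partial\subseteq\rad P'.
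\end{equation}

The complex $\Hom_b^\bullet(E,E)$ consists of free $R$-modules in degrees $-1,0,1$. Its last differential is split surjective by \eqref{eq: approx}. Since $b$ is symmetric, this complex is isomorphic to its $R$-dual, so its first differential is split injective. Hence its cohomology is free and concentrated in degree $0$. By \eqref{eq: characters}, its Euler characteristic is the inner product of $\chi-\psi$ with itself, which is $2$. Thus $E$ is spherical. The characters of $H^0(\Q_2\otimes E)$ and $H^{-1}(\Q_2\otimes E)$ have difference $\chi-\psi$, and the dimensions of the endomorphism algebras of these two modules add up to $2$. This proves (a).

As $\vp$ fixes the isomorphism classes of $P$ and $P'$, there are $\vp$-semilinear automorphisms $\sigma_0$ of $P$ and $\sigma'$ of $P'$. Both $\sigma_0\partial\sigma'^{-1}$ and $\sigma_0^{-1}\partial\sigma'$ are $b$-linear, so they factor through $\partial$. It follows that $\sigma_0(\im\partial)=\im\partial$, and that $\sigma_0\partial\sigma'^{-1}=\partial\rho$ for some $\rho\in\End_b(P')$ with $\im\rho+\ker\partial=P'$. By \eqref{eq: approx}, $\rho$ is surjective, and hence bijective. Now $\sigma=(\rho\sigma',\sigma_0)$ satisfies (b).
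\end{proof}

A $b$-linear chain automorphism $\gamma$ of $E$ acts on the absolutely irreducible modules $H^0(\Q_2\otimes E)$ and $H^{-1}(\Q_2\otimes E)$ by scalars, which we denote by $\gamma_\chi$ and $\gamma_\psi$. These lie in $R^\times$, since $\gamma$ preserves a lattice in each module. This applies in particular to $\sigma^4$. The next lemma shows that the units of Section \ref{sec: units} prevent $\sigma$ from having order $4$.

\begin{lem}\label{lem: ratio}
In the situation of Lemma \ref{lem: spherical}, we have $(\sigma^4)_\chi/(\sigma^4)_\psi\in U_a\setminus U_{a+1}$.
\end{lem}

\begin{proof}
Let $\gamma$ be a $b$-linear chain automorphism of $E$. By Higman's criterion, an endomorphism of a projective $RN$-module is a relative trace from the trivial subgroup, so its trace over $R$ lies in $|N|R=2^aR$. Taking the alternating sum of the traces of $\gamma$, we get
\[
\gamma_\chi\chi(1)-\gamma_\psi\psi(1)\in2^aR.
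\]
The degrees $\chi(1)$ and $\psi(1)$ are odd and are congruent modulo $2^a$. Hence $\gamma_\chi/\gamma_\psi\in U_a$.

Multiplication by $u_1$ is an $\alpha$-semilinear chain automorphism of $E$, and it commutes with $\sigma$ because $\vp(u_1)=u_1$. So $\gamma=u_1^{-1}\sigma^2$ is $b$-linear, and $\sigma^4=u_1^2\gamma^2$. By Proposition \ref{prop: units}, for either choice of $(\chi,\psi)$, the scalars by which $u_1^2$ acts on $\chi$ and on $\psi$ have ratio $s^2$. Therefore,
\[
(\sigma^4)_\chi/(\sigma^4)_\psi=s^2(\gamma_\chi/\gamma_\psi)^2\in s^2U_{a+1}=U_a\setminus U_{a+1}.\qedhere
\]
\end{proof}

\subsection{The product of the two twists}

\begin{prop}\label{prop: X}
There are a bounded complex $X$ of $b$-$b$-bimodules and an $R$-linear chain automorphism $\Psi$ of $X$ such that the following hold:
\begin{enumerate}
\item[(a)] As a complex of left modules, $X$ is a tilting complex, and right multiplication gives an isomorphism $b\to\End_{\cK(b)}(X)^{\op}$.
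\item[(b)] $\Psi(x\omega x')=\vp(x)\Psi(\omega)\vp(x')$ for all $x,x'\in b$ and $\omega\in X$.
\item[(c)] In $\cK(b)$, the map $\Psi^4$ equals right multiplication by $c=[\lambda,\lambda^{-1},\mu,\mu^{-1}]$ for some $\lambda,\mu\in U_a\setminus U_{a+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$, $\sigma$, and $(\chi,\psi)$ be as in Lemma \ref{lem: spherical}. On $\Hom_b^\bullet(E,b)$, define $\sigma^\vee(f)=\vp\circ f\circ\sigma^{-1}$. Evaluation intertwines $\sigma^\vee\otimes\sigma$ with $\vp$. So these two maps define a chain automorphism $\Psi_E$ of the cone $X_E$, and $\Psi_E$ satisfies (b).

Write $M_\rho$ for the simple $KN$-module affording a character $\rho$. After extending scalars to $K$, the cohomology of $\Hom_b^\bullet(E,b)\otimes E$ is the sum of the four simple bimodules $M_\rho\otimes_KM_{\rho'}^*$ with $\rho,\rho'\in\{\chi,\psi\}$. On such a summand, $(\sigma^\vee\otimes\sigma)^4$ acts as $(\sigma^4)_\rho/(\sigma^4)_{\rho'}$. Evaluation maps the two summands with $\rho=\rho'$ isomorphically onto the corresponding simple factors of $K\otimes b$, and it is zero on the other two. Hence, if we ignore the grading,
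\begin{equation}\label{eq: cohomology}
H^*(K\otimes X_E)\cong(M_\psi\otimes_KM_\chi^*)\oplus(M_\chi\otimes_KM_\psi^*)\oplus\bigoplus_{\rho\neq\chi,\psi}M_\rho\otimes_KM_\rho^*,
\end{equation}
where $\rho$ runs over the remaining irreducible characters in $b$. The summands are pairwise nonisomorphic. The map $\Psi_E^4$ acts on the first as $(\sigma^4)_\psi/(\sigma^4)_\chi$, on the second as the inverse of this scalar, and on the others as the identity.

Now let $E_1$ and $E_2$ be the complexes for $(1,\St)$ and $(\xi_1,\xi_2)$, and let $\lambda$ and $\mu$ be the respective values of $(\sigma^4)_\psi/(\sigma^4)_\chi$. By Lemma \ref{lem: ratio}, $\lambda,\mu\in U_a\setminus U_{a+1}$. Set
\[
X=X_{E_1}\otimes_bX_{E_2},\qquad\Psi=\Psi_{E_1}\otimes\Psi_{E_2}.
\]
Then (b) holds. By Lemma \ref{lem: twist}, $X\otimes_b-$ is a self-equivalence of $\cK(b)$, which gives (a).

The map $\Psi^4$ is $b$-linear, so by (a) it equals right multiplication by some $c\in b$ in $\cK(b)$. These two maps then agree on
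\[
H^*(K\otimes X)\cong H^*(K\otimes X_{E_1})\otimes_{K\otimes b}H^*(K\otimes X_{E_2}).
\]
Since the pairs $\{1,\St\}$ and $\{\xi_1,\xi_2\}$ are disjoint, \eqref{eq: cohomology} shows that $c$ acts on $M_\rho^*$ as $\lambda,\lambda^{-1},\mu,\mu^{-1}$ for $\rho=1,\St,\xi_1,\xi_2$, respectively, and as the identity for the other $\rho$ in $b$. This proves (c).
\end{proof}

\subsection{The derived equivalence}

\begin{theo}\label{theo: derived}
Assume Hypotheses \ref{hyp: main}. Then $B_+$ and $B_-$ are derived equivalent as $R$-algebras.
\end{theo}

\begin{proof}
Let $X$, $\Psi$, and $c$ be as in Proposition \ref{prop: X}, and set $T=B_+\otimes_bX\in\cK(B_+)$. For $g\in Y$, let $\ell(g)\in\{0,1,2,3\}$ represent $\pi(g)$. Define $\epsilon(g,g')\in\{0,1\}$ by
\[
\ell(g)+\ell(g')=\ell(gg')+4\epsilon(g,g').
\]

As a complex of $b$-modules, $T=\bigoplus_{g\in Y}g\otimes X$. By Proposition \ref{prop: X}(b), the map $\omega\mapsto g\otimes\Psi^{-\ell(g)}(\omega)$ is an isomorphism $X\to g\otimes X$ of complexes of left $b$-modules. By adjunction,
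\begin{equation}\label{eq: adjunction}
\Hom_{\cK(B_+)}(T,T[i])\cong\bigoplus_{g\in Y}\Hom_{\cK(b)}(X,g\otimes X[i])\cong\bigoplus_{g\in Y}\Hom_{\cK(b)}(X,X[i]),
\end{equation}
and this vanishes for $i\neq0$. Since $b\in\langle X\rangle$, we also have $B_+\in\langle T\rangle$. So $T$ is a tilting complex. By Theorem \ref{theo: rickard}, it suffices to show that $\Gamma=\End_{\cK(B_+)}(T)^{\op}$ is isomorphic to $B_-$.

We write the elements of $\Gamma$ as operators on the right. Right multiplication on $X$ embeds $b$ in $\Gamma$. For $g\in Y$, define $r_g\in\Gamma$ by
\[
(\beta\otimes\omega)r_g=\beta g\otimes\Psi^{-\ell(g)}(\omega)\qquad(\beta\in B_+,\ \omega\in X).
\]
By \eqref{eq: adjunction} and Proposition \ref{prop: X}(a), the $r_g$ form a basis of $\Gamma$ as a left $b$-module. Parts (b) and (c) of Proposition \ref{prop: X} give
\[
r_gx=\vp^{\ell(g)}(x)\,r_g\quad(x\in b),\qquad r_gr_{g'}=r_{gg'}\,c^{-\epsilon(g,g')}.
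\]

By Proposition \ref{prop: fourth root}, there is a $\vp$-fixed unit $v\in b$ that induces $\alpha=\vp^2$ and satisfies $v^4=c$. It commutes with every $r_g$. Set $r'_g=v^{\ell(g)}r_g$. These elements again form a basis of $\Gamma$ over $b$, and
\begin{align*}
r'_gr'_{g'}&=v^{\ell(gg')}\,v^{4\epsilon(g,g')}\,r_{gg'}\,c^{-\epsilon(g,g')}=r'_{gg'},\\
r'_gx&=\vp^{3\ell(g)}(x)\,r'_g=\vp^{-\pi(g)}(x)\,r'_g.
\end{align*}
Therefore $xg\mapsto xr'_g$ is an isomorphism of $R$-algebras $B_-\to\Gamma$.
\end{proof}

If $\pi$ lifts to a larger cyclic group, then the unit $v$ alone identifies the two blocks modulo a power of $2$.

\begin{prop}\label{prop: mod}
Assume Hypotheses \ref{hyp: main}, and suppose that $\pi$ is the reduction of a homomorphism $\tilde\pi\colon Y\to\Z/2^{n+2}\Z$. Then $B_+/2^nB_+\cong B_-/2^nB_-$.
\end{prop}

\begin{proof}
Let $v$ be any unit given by Proposition \ref{prop: fourth root}. Then $v^{2^{n+2}}=[\lambda,\lambda^{-1},\mu,\mu^{-1}]^{2^n}$ lies in $1+2^nb$ by Lemma \ref{lem: central}. So $v^{\tilde\pi(g)}$ is well defined modulo $2^n$. Since $\vp(v)=v$, the map $g\mapsto v^{\tilde\pi(g)}g$ is a homomorphism from $Y$ to the unit group of $B_+/2^nB_+$. The image of $g$ acts on $b/2^nb$ as $\vp^{3\pi(g)}=\vp^{-\pi(g)}$. Thus $xg\mapsto xv^{\tilde\pi(g)}g$ is an isomorphism $B_-/2^nB_-\to B_+/2^nB_+$.
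\end{proof}

\section{The invariance question for fusion systems of blocks}\label{sec: fusion}

Set $\f_\pm=\f_S(G_\pm)$, where $S=D\rtimes Y$ as in Lemma \ref{lem: rigid}. The group $S$ records the action of $Y$ on $\langle d^2\rangle$, which is the same for both signs. We show that the fusion system also records the action of $Y$ on $\langle d\rangle$, which is not.

For $g\in Y$, set $\nu_\pm(g)=q^{\pm\pi(g)}\in(\Z/2^a\Z)^\times$. In the group $\PGL_2(\F)\rtimes Y$ containing $G_\pm$, we have
\begin{equation}\label{eq: conjugation}
d^jwd^{-j}=d^{2j}w,\qquad d^jgd^{-j}=d^{\,j(1-\nu_\pm(g))}g\qquad(j\in\Z,\ g\in Y).
\end{equation}
Since $1-\nu_\pm(g)$ is even, $d$ normalizes both $G_\pm$ and $S$. So conjugation by $d$ induces an automorphism of $\f_\pm$, which depends on the sign. The four-subgroups of $D$ are the groups $V_j=\langle z,d^{2j}w\rangle=d^jV_0d^{-j}$.

\begin{defn}
For a four-subgroup $V$ of $D$, let $Y_\pm(V)$ be the subgroup of those elements of $C_S(V)$ that are fixed by every element of order $3$ in $\Aut_{\f_\pm}(C_S(V))$.
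\end{defn}

\begin{lem}\label{lem: complements}
For all $j\in\Z$, we have $Y_\pm(V_j)=\{d^{\,j(1-\nu_\pm(g))}g\mid g\in Y\}$.
\end{lem}

\begin{proof}
By \eqref{eq: conjugation}, it suffices to show that $Y_\pm(V_0)=Y$. We use the classical fact that, for $r$ odd, a four-subgroup of $\PSL_2(r)$ is its own centralizer in $\PGL_2(r)$ and has normalizer $\Sym(4)$ there (see \cite[Section II.8]{Hup67}). Since $q\equiv1\pmod4$, we have $V_0\leq\PSL_2(q)$. Also $\PGL_2(q)\leq N$, because every element of $\F_q$ is a square in $\F$. Applying the fact with $r=q$ and with $r=q^4$, we see that $W=N_N(V_0)$ is isomorphic to $\Sym(4)$ and lies in $\PGL_2(q)$. In particular, $Y$ centralizes $W$.

It follows that $N_{G_\pm}(V_0)=W\times Y$ and $C_S(V_0)=V_0\times Y$. As $C_S(V_0)\cap N=V_0$, the normalizer of $C_S(V_0)$ in $G_\pm$ is also $W\times Y$. Therefore
\[
\Aut_{\f_\pm}(V_0\times Y)=\Aut(V_0)\times\Inn(Y).
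\]
This group has two elements of order $3$, and each has fixed subgroup $Y$.
\end{proof}

\begin{prop}\label{prop: fusion}
Assume Hypotheses \ref{hyp: main}. Then $\f_+\cong\f_-$ if and only if there is some $\beta\in\Aut(Y)$ with $\pi\circ\beta=-\pi$.
\end{prop}

\begin{proof}
Such an automorphism, together with the identity on $N$, gives an isomorphism $G_+\cong G_-$.

Conversely, let $\beta\in\Aut(S)$ be an isomorphism from $\f_+$ to $\f_-$. Since $O^2(G_\pm)=N$, Theorem \ref{theo: fusion facts}(a) gives $\beta(D)=D$. The group $D$ is dihedral of order at least $16$, so $\beta(d^2)=d^{2i}$ and $\beta(w)=d^{2j}w$ for some integers $i$ and $j$ with $i$ odd. After composing $\beta$ with the automorphism of $\f_-$ induced by $d^{-j}$, we may assume that $\beta(w)=w$. Then $\beta(V_0)=V_0$ and $\beta(V_1)=V_i$.

For each four-subgroup $V$ of $D$, the definition gives $\beta(Y_+(V))=Y_-(\beta(V))$. With $V=V_0$, Lemma \ref{lem: complements} shows that $\beta(Y)=Y$. With $V=V_1$, it shows that for each $g\in Y$,
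\[
\beta\bigl(d^{\,1-\nu_+(g)}g\bigr)=d^{\,i(1-\nu_+(g))}\beta(g)\in Y_-(V_i).
\]
The only element of $Y_-(V_i)$ in the coset $D\beta(g)$ is $d^{\,i(1-\nu_-(\beta(g)))}\beta(g)$. Since $d$ has order $2^a$ and $i$ is odd, it follows that $\nu_+(g)=\nu_-(\beta(g))$. Finally, $q$ has order $4$ modulo $2^a$, so $\pi(\beta(g))=-\pi(g)$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{theo: main}]
Since $5$ has order $4$ modulo $16$, the group $Y$ is a semidirect product $\langle t\rangle\rtimes\langle y\rangle$ of cyclic groups of orders $16$ and $2^{n+2}$. Define $\tilde\pi\colon Y\to\Z/2^{n+2}\Z$ by $\tilde\pi(t)=0$ and $\tilde\pi(y)=1$, and let $\pi$ be its reduction modulo $4$. Then $G_+$ and $G_-$ are the groups of Hypotheses \ref{hyp: main}. Part (1) is Theorem \ref{theo: derived}, part (2) is Proposition \ref{prop: mod}, and the Sylow $2$-subgroups are isomorphic by Lemma \ref{lem: rigid}.

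Suppose that $\f_+\cong\f_-$. By Proposition \ref{prop: fusion}, there is some $\beta\in\Aut(Y)$ with $\pi\circ\beta=-\pi$. The group $\ker\pi=\langle t\rangle\times\langle y^4\rangle$ is abelian, $\beta(y)\in y^{-1}\ker\pi$, and $\beta(t)=t^iy^{4j}$ for some $i$ and $j$. We have $y^{-1}ty=t^{13}$. So applying $\beta$ to the relation $yty^{-1}=t^5$ gives
\[
t^{13i}y^{4j}=t^{5i}y^{20j}.
\]
Hence $8i\equiv0\pmod{16}$, and $i$ is even. Thus $\beta(t)$ is a product of squares and lies in the Frattini subgroup of $Y$. But $t$ does not lie in the Frattini subgroup, since $Y=\langle t,y\rangle$ is not cyclic. This contradiction proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: many}]
Take $G_\pm$ as in Theorem \ref{theo: main}, and consider the direct products $G_+^{\,i}\times G_-^{\,r-i}$ for $0\leq i\leq r$. Each has Sylow $2$-subgroup $S^r$. Their principal blocks over $\cO$ are the algebras $\cO\otimes B_+^{\otimes i}\otimes B_-^{\otimes(r-i)}$, and these are derived equivalent by Theorems \ref{theo: rickard} and \ref{theo: derived}.

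Their fusion systems are the products $\f_+^{\,i}\times\f_-^{\,r-i}$. Since $\f_+\not\cong\f_-$, some indecomposable fusion system occurs with different multiplicities as a direct factor of $\f_+$ and of $\f_-$. By Theorem \ref{theo: fusion facts}(b), its multiplicity in $\f_+^{\,i}\times\f_-^{\,r-i}$ is an isomorphism invariant, and this multiplicity determines $i$. So the $r+1$ fusion systems are pairwise nonisomorphic. The last assertion follows from Theorem \ref{theo: fusion facts}(c).
\end{proof}

\appendix
\section{The decomposition matrix of the principal $2$-block of $\PSL_2(s^2)$}

The following table is taken from \cite{Bur76}. With $2^a=(s^2-1)_2$, the last row occurs $2^{a-2}-1$ times.

\begin{table}[h!]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{||c|c||c|c|c||}
\hline
Character & Degree & $L_0$ & $L_1$ & $L_2$\\
\hline\hline
$1$ & $1$ & 1 & 0 & 0\\
$\St$ & $s^2$ & 1 & 1 & 1\\
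$\xi_1$ & $(s^2+1)/2$ & 1 & 1 & 0\\
$\xi_2$ & $(s^2+1)/2$ & 1 & 0 & 1\\
$\chi_\theta$ & $s^2+1$ & 2 & 1 & 1\\
\hline
\end{tabular}
\medskip
\caption{Decomposition numbers for $B_0(\Z_2\PSL_2(s^2))$, $s$ odd}\label{tab: dec}
\end{table}

\end{document}
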